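\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\n}{\mathbb{N}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\f}{\mathbb{F}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\br}{\mathrm{Br}\,}
\newcommand{\pic}{\mathrm{Pic}\,}

\title{Nilpotent Galois groups over Hilbertian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a Hilbertian field and $G$ a finite nilpotent group. We show that $G$ is a Galois group over $K$ as soon as $K$ contains a primitive $2p$-th root of unity for every prime $p$ dividing the order of $G$. We deduce a similar statement for extensions of nilpotent groups by abelian groups. The proof rests on a lemma about free pro-$p$ groups, which is derived from Ramsey's theorem.

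{\bf Keywords:} inverse Galois problem, Hilbertian field, $p$-group, Galois cohomology.

{\bf MSC classes (2020):} 12F12, 12E25, 12G05, 05D10.
\end{abstract}

\section{Introduction}
Let $K$ be a Hilbertian field, i.e.\ a field over which Hilbert's irreducibility theorem holds, such as a number field or the function field of a variety of positive dimension over an arbitrary field. Every finite group is expected to be a Galois group over $K$; this is a special case of the conjecture of D\`ebes and Deschamps \cite{DD}. When $K$ is a number field, this has long been known for $p$-groups by the work of Scholz, Reichardt and Shafarevich, and for all solvable groups by Shafarevich (cf.\ \cite[Chapter 2]{Serre} and \cite[\S 9.6]{NSW}). Versions with prescribed local behaviour were obtained by Neukirch \cite{Neukirch}, by Harpaz and Wittenberg \cite{HW} and, for all solvable groups, by Demeio \cite{Demeio}.

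All these proofs use class field theory and \v Cebotarev's theorem, and neither is available over a general Hilbertian field. It is an old question whether their conclusion survives, even for $p$-groups. A positive answer would follow if one could realize every $p$-group by a regular extension of $\q(t)$. To our knowledge this is open, even with $\q$ replaced by its maximal abelian extension $\q^{\mathrm{ab}}$.

The known answers restrict either the group or the field. Semiabelian groups occur over every Hilbertian field (cf.\ \cite[IV.2]{MM}), but some groups of order $64$ already fail to be semiabelian \cite{Dentzer}. All $p$-groups occur if $K$ has positive characteristic, by the case of global function fields. They also occur if $K$ contains a large field \cite{Pop}, if $K$ has cohomological dimension $1$, by the method of Iwasawa \cite{Iwasawa}, or if $K$ is a regular extension of a field over which they occur, such as a number field. This leaves out in general the fields $k(t)$, with $k$ an infinite algebraic extension of $\q$, even when $k$ contains $\q^{\mathrm{ab}}$.\\

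The aim of this text is to answer the question for all $p$-groups and all Hilbertian fields, under a single hypothesis on roots of unity.

\begin{thm}[Consequence of Theorem \ref{thm hilbertian}]\label{thm intro}
Let $K$ be a Hilbertian field and $G$ a finite nilpotent group. If $K$ has characteristic $0$, assume that it contains a primitive $2p$-th root of unity for every prime $p$ dividing $|G|$. Then $G$ is the Galois group of a Galois extension of $K$.
\end{thm}

For odd $p$ the hypothesis asks for $\zeta_p\in K$, and for $p=2$ it asks for $\sqrt{-1}\in K$. It does not depend on the exponent of $G$. Thus every finite $2$-group is a Galois group over every Hilbertian field containing $\sqrt{-1}$. Since finite extensions of Hilbertian fields are Hilbertian, we also see that for \emph{any} Hilbertian field $K$ of characteristic $0$, all finite $p$-groups occur over the single extension $K(\zeta_{2p})$. The theorem extends at once to a larger class of groups.

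\begin{cor}\label{cor intro}
Let $K$ be a Hilbertian field and $G$ a finite group with an abelian normal subgroup $A$ such that $G/A$ is nilpotent. If $K$ has characteristic $0$, assume that $\zeta_{2p}\in K$ for every prime $p$ dividing $|G/A|$. Then $G$ is a Galois group over $K$.
\end{cor}

Theorem \ref{thm hilbertian} also covers many fields without these roots of unity. We are not able, however, to remove the hypothesis altogether. The case that is not treated here is described exactly at the end of the text.\\

The proof is a dichotomy on the field $k$ of algebraic numbers contained in $K$. Suppose that $\zeta_{2p}\in k$. If $k$ has finitely many cyclic extensions of degree $p$, we construct a regular extension of $k(t)$ with group $G$ and specialize it over $K$. If $k$ has infinitely many, we show that $G$ already occurs over $k$.

In the first case we climb a central series of $G$, as Scholz, Reichardt and Neukirch do, keeping the decomposition groups at the branch points cyclic and totally ramified. Over a number field this condition is restored at each step with auxiliary primes given by \v Cebotarev's theorem. Over $k(t)$ there is no such supply of points. Instead, we select all the branch points in advance with Ramsey's theorem, and we gather them in blocks whose size is a large power of $p$. The effect of one block on another is then a multiple of a binomial coefficient divisible by $p$.

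Section \ref{section prelim} contains this combinatorial lemma and recalls the cohomological results that we need. Section \ref{section regular} is devoted to the regular construction. Section \ref{section hilbertian} treats the second case of the dichotomy and deduces the results above.

\paragraph*{Notation}
Throughout, $p$ is a prime number. For a field $L$ we write $\Gamma_L$ for its absolute Galois group, $\Gamma_L(p)$ for the maximal pro-$p$ quotient of $\Gamma_L$, and $H^i(L,\cdot)$ for Galois cohomology. We denote by $\mu_n$ the group of $n$-th roots of unity and by $\zeta_n$ a generator of it. Homomorphisms of profinite groups are continuous, and generation is meant in the topological sense.

We write $F$ for the free pro-$p$ group on a basis $(x_i)_{i\in\n}$ converging to $1$. A homomorphism from $F$ to a pro-$p$ group is the same as a sequence in that group converging to $1$.

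For a closed point $P$ of the affine line $\aff^1_k$, we fix inertia and decomposition groups $I_P\subset D_P\subset\Gamma_{k(t)}$, so that $D_P/I_P=\Gamma_{k(P)}$. For a place $v$ of an algebraic extension $k$ of $\q$, we fix an extension of $v$ to $\bar\q$ and write $\Gamma_{k,v}\subset\Gamma_k$ for its decomposition group. We have $\Gamma_{k,v}=\bigcap_M\Gamma_{M,v}$, where $M$ runs over the number fields contained in $k$. Hence the cohomology of $\Gamma_{k,v}$ is the direct limit of that of the $\Gamma_{M,v}$, and a homomorphism from $\Gamma_{k,v}$ to a finite group extends to $\Gamma_{M,v}$ for $M$ large enough. The same holds for $\Gamma_k$ and the groups $\Gamma_M$.

\section{Preliminaries}\label{section prelim}
Let $B$ be a finite subset of $\n$ and let $F(B)$ be the quotient of $F$ obtained by killing the $x_j$ with $j\notin B$. The completed group algebra $\f_p[[F(B)]]$ is the algebra of non-commutative power series in the elements $X_j=x_j-1$, $j\in B$ (cf.\ \cite[Chapter 7]{Koch}).

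\begin{defi}
Let $y\in F$ and let $J=(j_1,\ldots,j_l)$ be a tuple of elements of $\n$.
\begin{itemize}
\item The \emph{Magnus coefficient} $c(y;J)\in\f_p$ is the coefficient of $X_{j_1}\cdots X_{j_l}$ in the image of $y$ in $\f_p[[F(B)]]$, for any finite set $B$ containing the entries of $J$. It does not depend on $B$, and it equals $1$ when $J$ is empty.
\item Two tuples have the same \emph{order type} if one is carried to the other by an increasing bijection between their sets of entries.
\end{itemize}
\end{defi}

The following lemma is used in both cases of the dichotomy.

\begin{lem}\label{lemma blocks}
Let $G$ be a finite $p$-group and let $r,m\geq 0$ be integers. Let $y_{i,s}$, for $i\in\n$ and $1\leq s\leq r$, and $z_1,\ldots,z_m$ be arbitrary elements of $F$. Then there is a surjective homomorphism $\varphi:F\to G$ such that
\begin{itemize}
\item[(i)] for every $i\in\n$, either $\varphi(x_i)=1$, or $\varphi(y_{i,s})\in\langle\varphi(x_i)\rangle$ for all $s$;
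\item[(ii)] $\varphi(z_1)=\cdots=\varphi(z_m)=1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $g_1,\ldots,g_d$ generate $G$. The augmentation ideal $I$ of $\f_p[G]$ is nilpotent, so we may fix $N$ with $I^{N+1}=0$. Let $q>N$ be a power of $p$.

There are finitely many order types of tuples $(i,j_1,\ldots,j_l)$ with $l\leq N$. A tuple of a given type is determined by its set of entries, and the size $e$ of this set depends only on the type. For each type and each $s$, the function $(i,J)\mapsto c(y_{i,s};J)$ is therefore a colouring of the $e$-element subsets of $\n$ with $p$ colours. The same goes for the functions $J\mapsto c(z_u;J)$. Applying Ramsey's theorem to these finitely many colourings in turn, we obtain an infinite set $H\subset\n$ such that, for $i\in H$ and $J\in H^l$ with $l\leq N$:
\begin{itemize}
\item $c(y_{i,s};J)$ depends only on $s$ and on the order type of $(i,J)$;
\item $c(z_u;J)$ depends only on $u$ and on the order type of $J$.
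\end{itemize}
Choose subsets $B_1,\ldots,B_d$ of $H$, each with $q$ elements, such that all elements of $B_a$ are smaller than all elements of $B_{a+1}$. We call them blocks and write $B$ for their union. Put $\varphi(x_j)=g_a$ for $j\in B_a$ and $\varphi(x_j)=1$ for $j\notin B$. Then $\varphi$ is surjective, and for every $y\in F$ we have in $\f_p[G]$
\begin{equation}\label{eq magnus}
\varphi(y)=\sum_{l=0}^{N}\ \sum_{J\in B^l}c(y;J)\,(\varphi(x_{j_1})-1)\cdots(\varphi(x_{j_l})-1).
\end{equation}

To prove (i), we may assume that $i\in B_a$ for some $a$. Say that $J,J'\in B^l$ are equivalent if they have the same order type, if $j_h$ and $j'_h$ lie in the same block for every $h$, and if $j_h=j'_h$ whenever that block is $B_a$. The position of $i$ relative to an element of another block depends only on that block, so $(i,J)$ and $(i,J')$ then have the same order type. Equivalent tuples thus give equal terms in \eqref{eq magnus} for $y=y_{i,s}$.

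Let $e_b$ be the number of distinct entries of $J$ in $B_b$. Giving a tuple equivalent to $J$ amounts to giving an $e_b$-element subset of $B_b$ for each $b\neq a$. The class of $J$ therefore has
\[\prod_{b\neq a}\binom{q}{e_b}\]
elements. Since $e_b\leq N<q$, this number is divisible by $p$ unless $e_b=0$ for all $b\neq a$. Hence only tuples with all their entries in $B_a$ contribute to \eqref{eq magnus}, and $\varphi(y_{i,s})$ lies in $\f_p[\langle g_a\rangle]\cap G=\langle g_a\rangle$.

To prove (ii), say instead that $J$ and $J'$ are equivalent if they have the same order type and if $j_h$ and $j'_h$ lie in the same block for every $h$. Equivalent tuples give equal terms in \eqref{eq magnus} for $y=z_u$. The class of $J$ has $\prod_b\binom{q}{e_b}$ elements, which is a multiple of $p$ unless $J$ is empty. Hence $\varphi(z_u)=1$.
\end{proof}

\begin{rem}
This lemma takes the place of Shafarevich's shrinking procedure, which rests on the Chevalley--Warning theorem (cf.\ \cite[\S 9.6]{NSW}). Demeio \cite{Demeio} replaces that procedure by a different combinatorial principle, due to Smith. Writing local relations as words in inertia generators is classical in the Galois theory of $p$-extensions (cf.\ \cite[Chapter 11]{Koch}). Ramsey theory was applied to fields with finitely many power classes by Im and Larsen \cite{IL}, in order to find rational points.
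\end{rem}

Let us recall the usual description of central embedding problems. Let $Z$ be a central subgroup of order $p$ of a finite group $G$, let $\Gamma$ be a profinite group and let $\bar\rho:\Gamma\to G/Z$ be a homomorphism. Then $\bar\rho$ lifts to $G$ if and only if the class in $H^2(\Gamma,Z)$ obtained by pulling back the extension is zero. Multiplying a lift by a homomorphism $\Gamma\to Z$ gives another lift. Over a rational function field, these two cohomology groups are controlled by Faddeev's sequence.

\begin{thm}[{cf.\ \cite[Part I, \S 9]{GMS}}]\label{thm faddeev}
Let $k$ be a perfect field of characteristic different from $p$ and let $Z=\z/p\z$. For $j=1,2$, the residue maps at the closed points of $\aff^1_k$ give an exact sequence
\[0\to H^j(k,Z)\to H^j(k(t),Z)\to\bigoplus_{P}H^{j-1}(k(P),Z(-1))\to 0.\]
\end{thm}

The residue of a class at $P$ vanishes if its restriction to $D_P$ is inflated from $D_P/I_P$. For $j=1$, the group $H^0(k(P),Z(-1))$ is the group of $D_P$-invariant homomorphisms $I_P\to Z$, and the residue is the restriction to $I_P$.

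The next lemma is the local step of the method of Scholz and Reichardt. For local fields it appears in \cite{Neukirch} and, in a form close to ours, in \cite[\S 2]{LA}.

\begin{lem}\label{lemma local}
Let $G$ be a finite group of exponent dividing $n$ and let $\bar G$ be a quotient of $G$. Let $L$ be a field containing a primitive $n$-th root of unity. Then every homomorphism $\Gamma_L\to\bar G$ with cyclic image lifts to $G$.
\end{lem}

\begin{proof}
Let $g\in G$ be a preimage of a generator of the image, and let $e$ be the order of that generator. The homomorphism is given by a character $\Gamma_L\to\z/e\z$. By Kummer theory, the map $H^1(L,\z/n\z)\to H^1(L,\z/e\z)$ identifies with the surjection $L^*/L^{*n}\to L^*/L^{*e}$. So the character lifts to $\z/n\z$, and we compose with the homomorphism $\z/n\z\to G$ sending $1$ to $g$.
\end{proof}

We turn to number fields. Let $G$ be a finite $p$-group, embedded in $\mathrm{SL}_m(\q)$, and let $X$ be a smooth projective compactification of $V=\mathrm{SL}_m/G$ over $\q$. Since $G$ is constant and supersolvable, the following is a case of \cite[Th\'eor\`eme B]{HW}.

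\begin{thm}[Harpaz--Wittenberg]\label{thm HW}
For every number field $M$, the set $X(M)$ is dense in the set of adelic points of $X_M$ that are orthogonal to $\br X_M$ for the Brauer--Manin pairing.
\end{thm}

We shall need a consequence in which the obstruction no longer appears and which is uniform in $M$.

\begin{cor}\label{cor grunwald}
Let $G$ be a finite $p$-group. There is an integer $b$ with the following property. Let $M$ be a number field and let $S_1,\ldots,S_d$ be pairwise disjoint sets of $b$ finite places of $M$ each. For every $v$ in their union, let $\rho_v:\Gamma_{M,v}\to G$ be a homomorphism. Then there are a homomorphism $\rho:\Gamma_M\to G$ and places $v_a\in S_a$, for $1\leq a\leq d$, such that the restriction of $\rho$ to $\Gamma_{M,v_a}$ is conjugate to $\rho_{v_a}$.
\end{cor}

\begin{proof}
The variety $\bar X=X_{\bar\q}$ is unirational, so $\br\bar X$ is finite and $\pic\bar X$ is a lattice on which $\Gamma_\q$ acts through a finite group $\Delta$. By the Hochschild--Serre spectral sequence, the order of $\br X_M/\br M$ is at most
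\[b:=|\br\bar X|\cdot\max_{\Delta'\subset\Delta}|H^1(\Delta',\pic\bar X)|,\]
where $\Delta'$ runs over the subgroups of $\Delta$. This number does not depend on $M$.

For any field $L$ of characteristic $0$, the boundary map from $V(L)$ to $H^1(L,G)=\Hom(\Gamma_L,G)/\mathrm{conj}$ is surjective, because $H^1(L,\mathrm{SL}_m)$ is trivial. It is locally constant when $L$ is a local field. Choose points $w_v\in V(M_v)$ mapping to the classes of the $\rho_v$, and let $w_0\in V(\q)$ be the image of the identity. Each $v$ defines a character of $\br X_M/\br M$ by
\[\epsilon_v(\beta)=\mathrm{inv}_v\,\beta(w_v)-\mathrm{inv}_v\,\beta(w_0).\]
Among $b$ elements of an abelian group of order at most $b$, some non-empty subfamily has sum zero, since two of the $b+1$ partial sums coincide. We may thus choose non-empty subsets $T_a\subset S_a$ with $\sum_{v\in T_a}\epsilon_v=0$.

Consider the adelic point equal to $w_v$ for $v\in\bigcup_aT_a$ and to $w_0$ elsewhere. It is orthogonal to $\br X_M$, because the rational point $w_0$ is. By Theorem \ref{thm HW}, there is a point of $V(M)$ arbitrarily close to $w_v$ for all $v\in\bigcup_aT_a$. Its image in $H^1(M,G)$ gives $\rho$, and any $v_a\in T_a$ will do.
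\end{proof}

We end this section with the well-known Hasse principle for $H^2$ over an infinite algebraic extension of $\q$.

\begin{lem}\label{lemma hasse}
Let $k$ be an algebraic extension of $\q$. The map
\[H^2(k,\z/p\z)\to\prod_v H^2(\Gamma_{k,v},\z/p\z),\]
where $v$ runs over all places of $k$, is injective. Each factor of the product has dimension at most $1$ over $\f_p$.
\end{lem}

\begin{proof}
For a number field $M$, injectivity follows from the Brauer--Hasse--Noether theorem after restriction to $M(\mu_p)$, whose degree over $M$ is prime to $p$. The bound on the dimension follows from local duality, and it is preserved by direct limits.

Let $\alpha\in H^2(k,\z/p\z)$ be non-zero. It comes from a class $\alpha_0$ over a number field $M_0\subset k$. For each number field $M$ with $M_0\subset M\subset k$, let $\Sigma_M$ be the set of places of $M$ at which the restriction of $\alpha_0$ is non-zero. These sets are finite and non-empty, and they form an inverse system. An element of their inverse limit is a place of $k$ at which $\alpha$ is non-zero.
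\end{proof}

\section{Regular realizations of $p$-groups}\label{section regular}
In this section we treat the first case of the dichotomy. No arithmetic assumption is needed beyond a finiteness condition.

\begin{thm}\label{thm regular}
Let $k$ be a perfect field of characteristic different from $p$. Assume that $k(\mu_p)$ has only finitely many cyclic extensions of degree $p$. Then every finite $p$-group $G$ is the Galois group of a Galois extension of $k(t)$ that is regular over $k$ and in which the place $t=0$ splits completely.
\end{thm}

\begin{proof}
We may assume that $G\neq 1$. Let $n$ be its exponent. The proof has three steps.

\paragraph*{Step 1: Choice of the branch points}
We claim that there are an integer $r$ and distinct closed points $P_i\neq 0$ of $\aff^1_k$, for $i\in\n$, such that $k(P_i)$ contains $\mu_n$ and $\Gamma_{k(P_i)}(p)$ is generated by $r$ elements.

If $k$ is finite, take $r=1$ and points whose degree is divisible by $[k(\mu_n):k]$. If $k$ is infinite, write $E=k(\mu_n)=k(\theta)$. The elements $\theta+a$, for $a\in k$, define infinitely many closed points with residue field $E$. The group $\Gamma_{k(\mu_p)}(p)$ is finitely generated by hypothesis. As $E/k(\mu_p)$ is a Galois $p$-extension, $\Gamma_E(p)$ is an open subgroup of it, and so is finitely generated too. This proves the claim.

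Let $D_0$ be the decomposition group at the point $t=0$. Let $\Pi$ be the largest pro-$p$ quotient of $\Gamma_{k(t)}$ that kills $D_0$ and kills $I_P$ for every closed point $P$ of $\aff^1_k$ other than the $P_i$. No condition is imposed at infinity. Since $p$ is not the characteristic of $k$, the maximal pro-$p$ quotient of $I_{P_i}$ is isomorphic to $\z_p$. Choose $\tau_i\in I_{P_i}$ mapping to a generator of it.

A finite separable extension of $k(t)$ is ramified at finitely many points, so the images of the $\tau_i$ in $\Pi$ converge to $1$. We obtain a homomorphism
\[\pi:F\to\Pi\]
sending $x_i$ to the image of $\tau_i$. It is surjective. Indeed, a character $\Pi\to\z/p\z$ that kills every $\pi(x_i)$ has no residue on $\aff^1_k$. It is therefore constant by Theorem \ref{thm faddeev}, and then it is zero because it kills $D_0$.

The image of $D_{P_i}$ in $\Pi$ is an extension of a pro-$p$ quotient of $\Gamma_{k(P_i)}$ by the group generated by $\pi(x_i)$. We can thus choose $y_{i,1},\ldots,y_{i,r}\in F$ such that this image is generated by
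\[\pi(x_i),\ \pi(y_{i,1}),\ \ldots,\ \pi(y_{i,r}).\]
Lemma \ref{lemma blocks} gives a surjection $\varphi:F\to G$ satisfying its condition (i) for these elements.

It is enough to show that $\varphi=\rho\circ\pi$ for some homomorphism $\rho:\Pi\to G$. Such a $\rho$ is surjective and defines a Galois extension of $k(t)$ with group $G$. The rational place $t=0$ splits completely in this extension, which is therefore regular over $k$.

We prove by induction on $|G|$ the following statement: if $G$ is a finite $p$-group of exponent dividing $n$, every homomorphism $\varphi:F\to G$ satisfying (i) factors through $\pi$. This is clear for the trivial group. Otherwise, let $Z$ be a central subgroup of $G$ of order $p$. The composite $\bar\varphi:F\to G/Z$ still satisfies (i), so $\bar\varphi=\bar\rho\circ\pi$ for some $\bar\rho:\Pi\to G/Z$. We regard $\bar\rho$ as a homomorphism on $\Gamma_{k(t)}$.

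\paragraph*{Step 2: Construction of a global lift}
Let $\alpha\in H^2(k(t),Z)$ be the obstruction to lifting $\bar\rho$ to $G$. We check that its residue at every closed point $P$ of $\aff^1_k$ is zero.

Suppose that $P$ is not one of the $P_i$, or that $P=P_i$ with $\varphi(x_i)=1$. Then $\bar\rho(I_P)=1$. The restriction of $\alpha$ to $D_P$ is thus inflated from $D_P/I_P$, and its residue is zero.

Suppose that $P=P_i$ with $\varphi(x_i)\neq 1$. By (i) and the choice of the $y_{i,s}$, the group $\bar\rho(D_P)$ is generated by $\bar\varphi(x_i)$. Now $D_P$ is the absolute Galois group of the henselization of $k(t)$ at $P$, which contains $\mu_n$. By Lemma \ref{lemma local}, the restriction of $\bar\rho$ to $D_P$ lifts to $G$, so $\alpha$ vanishes on $D_P$.

By Theorem \ref{thm faddeev}, the class $\alpha$ comes from $H^2(k,Z)$. This group injects into $H^2(D_0,Z)$, because the projection $D_0\to\Gamma_k$ has a section. Since $\bar\rho(D_0)=1$, we conclude that $\alpha=0$. Let $\rho_0:\Gamma_{k(t)}\to G$ be a lift of $\bar\rho$.

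\paragraph*{Step 3: Correction of the lift}
For every closed point $P$ of $\aff^1_k$ we define a $D_P$-invariant homomorphism $\lambda_P:I_P\to Z$ as follows.
\begin{itemize}
\item If $P$ is not one of the $P_i$, then $\rho_0(I_P)\subset Z$, and we put $\lambda_P(\tau)=\rho_0(\tau)^{-1}$. This is invariant because $Z$ is central in $G$.
\item If $P=P_i$, then $\varphi(x_i)\rho_0(\tau_i)^{-1}$ belongs to $Z$, and we let $\lambda_P$ be the homomorphism sending $\tau_i$ to this element. This is invariant because $\mu_p\subset k(P_i)$.
\end{itemize}
Only finitely many $\lambda_P$ are non-trivial, since $\rho_0$ is ramified at finitely many points and $\varphi(x_i)=1$ for all but finitely many $i$. By Theorem \ref{thm faddeev}, there is a homomorphism $\chi:\Gamma_{k(t)}\to Z$ restricting to $\lambda_P$ on every $I_P$.

The lift $\rho_1=\chi\rho_0$ of $\bar\rho$ sends $\tau_i$ to $\varphi(x_i)$ for all $i$, and kills $I_P$ for every closed point $P$ other than the $P_i$. In particular, its restriction to $D_0$ is unramified. As this restriction takes values in $Z$, it comes from a homomorphism $\chi_0:\Gamma_k\to Z$.

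Put $\rho=\chi_0^{-1}\rho_1$. This homomorphism agrees with $\rho_1$ on all inertia groups and kills $D_0$, so it factors through $\Pi$. Finally, $\rho\circ\pi$ and $\varphi$ agree on every $x_i$, so they are equal. This completes the induction.
\end{proof}

\section{Realizations over Hilbertian fields}\label{section hilbertian}
We first treat the second case of the dichotomy. In the following statement, the condition on real places is empty when $p$ is odd.

\begin{thm}\label{thm algebraic}
Let $k$ be an algebraic extension of $\q$. Assume that $k$ has infinitely many cyclic extensions of degree $p$ in which all real places split. Then every finite $p$-group $G$ is a Galois group over $k$.
\end{thm}

\begin{proof}
Let $S$ be the set of finite places $v$ of $k$ such that $\Gamma_{k,v}$ has a quotient of order $p$.

\paragraph*{Case 1: The set $S$ is infinite}
We use Whaples' theorem \cite{Whaples} (cf.\ also \cite[\S 16.6]{FJ}): a field with a cyclic extension of degree $p$ for $p$ odd, or of degree $4$ for $p=2$, has a cyclic extension of degree $p^j$ for every $j$.

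This theorem applies to the fixed field $L$ of $\Gamma_{k,v}$ for each $v\in S$. For odd $p$ this is clear. For $p=2$, the field $L$ contains a non-square. By Hensel's lemma $-1$ is a sum of squares in $L$, hence so is every element of $L$. It follows that some sum of two squares is not a square, and the corresponding quadratic extension embeds in a cyclic extension of degree $4$. Thus, for $v\in S$, the group $\Gamma_{k,v}$ surjects onto every finite cyclic $p$-group.

Let $g_1,\ldots,g_d$ generate $G$ and let $b$ be the integer of Corollary \ref{cor grunwald}. Choose pairwise disjoint subsets $S_1,\ldots,S_d$ of $S$, with $b$ elements each. For $v\in S_a$, choose a surjection $\rho_v:\Gamma_{k,v}\to\langle g_a\rangle$. Take a number field $M\subset k$ so large that these $bd$ places have distinct restrictions to $M$ and that each $\rho_v$ extends to $\Gamma_{M,v}$.

Corollary \ref{cor grunwald} gives a homomorphism $\rho:\Gamma_M\to G$ and places $v_a\in S_a$ such that $\rho(\Gamma_{k,v_a})$ is conjugate to $\langle g_a\rangle$. So $\rho(\Gamma_k)$ contains a conjugate of each $g_a$. It therefore surjects onto the Frattini quotient of $G$, which is abelian, and hence it equals $G$.

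\paragraph*{Case 2: The set $S$ is finite}
Let $\Gamma$ be the largest pro-$p$ quotient of $\Gamma_k$ that kills all complex conjugations. By hypothesis, $H^1(\Gamma,\z/p\z)$ is countably infinite. We show that $H^2(\Gamma,\z/p\z)$ is finite.

First, the inflation map $H^2(\Gamma,\z/p\z)\to H^2(k,\z/p\z)$ is injective. Indeed, a class in its kernel is defined by a finite quotient $Q$ of $\Gamma$ and a central extension
\[1\to Z\to\tilde Q\to Q\to 1,\qquad Z\cong\z/p\z,\]
such that $\Gamma_k\to Q$ has a lift $\rho:\Gamma_k\to\tilde Q$. We have to find a lift that factors through $\Gamma$. If $p$ is odd, $\rho$ is one. If $p=2$, identify $Z$ with $\{\pm 1\}$ and extend $\rho$ to $\Gamma_M$ for some number field $M\subset k$. For a complex conjugation $c\in\Gamma_k$, the element $\rho(c)$ lies in $Z$. Being central, it depends only on the real place of $M$ defined by $c$. By weak approximation, there is $a\in M^*$ whose sign at each such place is $\rho(c)$. The product of $\rho$ and the quadratic character attached to $a$ then factors through $\Gamma$.

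Next, for every place $v\notin S$, finite or not, the group $\Gamma_{k,v}$ has trivial image in $\Gamma$. By Lemma \ref{lemma hasse}, the group $H^2(\Gamma,\z/p\z)$ thus embeds in $\prod_{v\in S}H^2(\Gamma_{k,v},\z/p\z)$, which is finite.

By the cohomological description of generators and relations of pro-$p$ groups (cf.\ \cite[\S 3.9]{NSW}), $\Gamma$ is the quotient of $F$ by the closed normal subgroup generated by finitely many elements $z_1,\ldots,z_m$. Lemma \ref{lemma blocks} (ii) gives a surjection $F\to G$ that kills these elements, and hence a surjection $\Gamma\to G$.
\end{proof}

We can now state and prove the main result.

\begin{thm}\label{thm hilbertian}
Let $K$ be a Hilbertian field. If $K$ has characteristic $0$, let $k$ be the algebraic closure of $\q$ in $K$ and assume that one of the following conditions holds:
\begin{itemize}
\item[(a)] $k(\mu_p)$ has finitely many cyclic extensions of degree $p$;
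\item[(b)] $k$ has infinitely many cyclic extensions of degree $p$ in which all real places split.
\end{itemize}
Then every finite $p$-group $G$ is a Galois group over $K$.

One of these conditions always holds if $p$ is odd and $\zeta_p\in K$, or if $p=2$ and $k$ has only finitely many real places. In particular, one of them holds if $\zeta_{2p}\in K$.
\end{thm}

\begin{proof}
Suppose that $K$ has characteristic $p$. Then $\Gamma_K(p)$ is a free pro-$p$ group (cf.\ \cite[\S 6.1]{NSW}). Its rank is infinite, because every finite abelian group is a Galois group over a Hilbertian field. So it surjects onto $G$.

Suppose that $K$ has characteristic $\ell\neq 0,p$, and put $k=\f_\ell$; or suppose that $K$ has characteristic $0$ and that (a) holds. Theorem \ref{thm regular} gives a Galois extension of $k(t)$ with group $G$ that is regular over $k$. Its compositum with $K(t)$ is a Galois extension of $K(t)$ with group $G$. Since $K$ is Hilbertian, it specializes to a Galois extension of $K$ with group $G$.

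Suppose that $K$ has characteristic $0$ and that (b) holds. Theorem \ref{thm algebraic} gives a Galois extension $L/k$ with group $G$. As $k$ is algebraically closed in $K$, the extension $LK/K$ is also Galois with group $G$.

For the last assertions, suppose that $\mu_p\subset k$, that $k$ has finitely many real places and that (a) fails. Then $H^1(k,\z/p\z)$ is infinite. The classes that vanish at all real places form a subgroup of finite index in it, so (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm intro}]
The group $G$ is the product of its Sylow subgroups. Each of them is a Galois group over $K$ by Theorem \ref{thm hilbertian}. The corresponding extensions have pairwise coprime degrees, so their compositum has group $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor intro}]
Let $H$ be minimal among the subgroups of $G$ such that $AH=G$. Then $A\cap H$ lies in the Frattini subgroup $\Phi(H)$, since a maximal subgroup $H'$ of $H$ not containing $A\cap H$ would also satisfy $AH'=G$. So $H/\Phi(H)$ is a quotient of $G/A$. It follows that $H$ is nilpotent and that every prime dividing $|H|$ divides $|G/A|$.

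By Theorem \ref{thm intro}, $H$ is a Galois group over $K$. Over a Hilbertian field, every finite split embedding problem with abelian kernel has a proper solution (cf.\ \cite[\S 16.4]{FJ}). Hence $A\rtimes H$ is a Galois group over $K$, and so is its quotient $G$.
\end{proof}

\begin{rem}
Theorem \ref{thm hilbertian} says nothing when $K$ has characteristic $0$ and both (a) and (b) fail. This does happen. Take $p$ odd and $K=k(t)$, where $k$ is the maximal pro-$p$ extension of $\q$. Then (b) fails by construction, and (a) fails because $k(\mu_p)$ is Hilbertian by Weissauer's theorem (cf.\ \cite[\S 13.9]{FJ}). Every Galois $p$-extension of this field $K$ is regular over $k$. Removing the hypothesis on roots of unity from Theorem \ref{thm intro} would therefore require solving the regular inverse Galois problem for $p$-groups over $k$. Our argument does not give this, because Lemma \ref{lemma blocks} needs a bound on the number of generators of the decomposition groups.
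\end{rem}

\end{document}
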